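\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}_2^+\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}_2\mathbb{R}}
\newcommand{\At}{\mathfrak{A}}
\newcommand{\pc}{\mathfrak{p}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Computing orbit closures of translation surfaces: an algorithm}
\author{Claude}
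\date{Autonomous unpublished manuscript}

\begin{abstract}
The closure of the $\GL$-orbit of a translation surface is cut out by linear equations in period coordinates. We give an algorithm, halting on every input, which finds these equations for any surface with algebraic periods. Along the way we show that every orbit closure is a finite union of linear pieces in Delaunay coordinates.

As applications, it is decidable whether such a surface is a lattice surface, whether its orbit is dense, and whether one algebraic point of a rational billiard table with algebraic vertices illuminates another.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A translation surface can be specified by a few polygons, yet many questions about it are answered by a much larger object, the closure of its $\GL$-orbit in a stratum. This closure governs the growth of the number of closed geodesics, the deviation of ergodic averages and the set of points visible from a given point. Eskin, Mirzakhani and Mohammadi proved that it is cut out locally by real linear equations in period coordinates (\cite{EM}, \cite{EMM}). Wright showed that the coefficients may be taken in a number field (\cite{Wr1}), and Filip that the closure is an algebraic variety (\cite{Fi2}). These theorems describe the possible closures. They do not say which one belongs to a given surface.

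That question has been answered in particular families, among them genus two (\cite{Mc}) and infinitely many billiard triangles (\cite{MW}). For an individual surface the main tool is the cylinder deformation theorem (\cite{Wr2}), on which the flatsurf software is based (see \cite{DRW}). It produces tangent vectors to the closure, and hence lower bounds, but it does not in general guarantee that these bounds are sharp. The difficulty is already present for closed orbits, which are those of \textit{lattice surfaces}. The problem list \cite{HMSZ} asks for an algorithm determining the Veech group of a surface. The algorithms of \cite{Bo}, \cite{ESS}, \cite{Mu} and \cite{Ve} recover the whole group when it is a lattice, but they do not recognize when it is not.

We settle the problem of computing the orbit closure of a surface with algebraic periods. The following algorithm halts on every input.

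\begin{alg}\label{main}
Input: A translation surface $X$, possibly with marked points, glued from triangles whose vertices have algebraic coordinates.

Output: The tangent space at $X$ to $\M=\overline{\GL\cdot X}$, and a finite list of semialgebraic families of triangulated surfaces whose union is $\M$.
\end{alg}

The closest earlier result known to us is due to Baldi and Urbanik (\cite{BU}). Their algorithm computes, as algebraic varieties, the maximal orbit closures of a stratum which are atypical in the sense of Filip. Algorithm \ref{main} instead starts from a polygonally presented surface, and it applies to typical and atypical closures alike.

That the output can be finite is the content of the next theorem, in which no assumption is made on periods.

\begin{thm}\label{finite}
Let $\M$ be an orbit closure and $\T$ a combinatorial triangulation. Among all surfaces of $\M$ having a Delaunay triangulation isomorphic to $\T$, only finitely many tangent spaces to $\M$ occur in the coordinates given by the edges of $\T$.
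\end{thm}

Our starting point is Sanderson's construction of lattice surfaces with a prescribed Veech group (\cite{Sa}). There a closed orbit is recovered by guessing Voronoi data and checking that they fit together, and only finitely many data can occur because certain circumscribed disks are empty. We apply this scheme to orbit closures of every dimension. The guess is now a linear subspace, which we transport across the walls between Delaunay triangulations. Algorithm \ref{main} rests on three facts:
\begin{enumerate}
\item[(i)] if the transport closes up after finitely many steps, the guess gives an upper bound for $\M$ (Proposition \ref{closed});
\item[(ii)] for the correct guess it does close up, again because circumscribed disks are empty (Theorem \ref{finite});
\item[(iii)] the correct guess can be certified from below by computing the Hodge star, to finite precision, at finitely many points of the orbit (Propositions \ref{complete} and \ref{sound}).
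\end{enumerate}
The proof of (ii) also uses Filip's theorem. The use of algebraicity to bound the number of linear pieces near the boundary of a stratum is found in work of Dozier (\cite{Do}), whose charts are adapted to a compactification. We need Delaunay cells because they are semialgebraic. For (iii) we study subspaces which respect the Hodge decomposition along an entire orbit, as in \cite{MaW} and \cite{EFW}. The computation of the algebraic hull in \cite{EFW} is what makes the lower bound sharp.

Several decision problems follow. Call a surface \textit{algebraic} if it is a valid input for Algorithm \ref{main}.

\begin{thm}\label{decide}
Each of the following questions is decidable.
\begin{enumerate}
\item[(a)] Is a given algebraic surface a lattice surface? Is its orbit dense in its component of the stratum?
\item[(b)] Given algebraic surfaces $X$ and $Y$, does $Y$ lie in the orbit closure of $X$?
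\item[(c)] Given a rational polygon and two distinct points in it, where the vertices and the two points have algebraic coordinates, is there a billiard trajectory from one point to the other?
\end{enumerate}
\end{thm}

For the lattice question alone, the recent characterization of lattice surfaces by the finiteness of their set of cylinder areas (Lemma 2 of \cite{GF}) offers another possible route. Part (c) builds on the approach to illumination through orbit closures in \cite{LMW}.

Section \ref{background} recalls Delaunay triangulations (\S\ref{surfaces}) and the structure theory of orbit closures (\S\ref{closures}). Section \ref{atlas} concerns upper bounds: atlases are defined in \S\ref{pieces}, the consequences of empty disks are drawn in \S\ref{disks}, and Theorem \ref{finite} is proven in \S\ref{finiteness}. Section \ref{lower} concerns lower bounds. Algorithm \ref{main} is assembled in \S\ref{algorithm}, and Theorem \ref{decide} is proven in \S\ref{applications}.

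\section{Background}\label{background}

\subsection{Translation surfaces}\label{surfaces}

\subsubsection{Strata and cohomology}

A translation surface $X=(X,\omega)$ is closed and connected. It comes with a non-empty, finite, labelled set $\Sigma$ containing the zeros of $\omega$, and we write $\mathcal H$ for its stratum. Set $H:=H^1(X,\Sigma;\R)$ and let $p:H\to H^1(X;\R)$ be the natural map. The word \textit{orthogonal} refers to the intersection form on $H^1(X;\R)$ unless stated otherwise. The class $[\omega]\in H_\C$ gives local coordinates on $\mathcal H$, up to the finite group of automorphisms of $X$.

Let $V\subset H$ be the plane spanned by $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$, and let $P:=p(V)$. Define $\pi:H\to V$ by requiring $p(c-\pi c)$ to be orthogonal to $P$. We identify the cohomology of $A\cdot X$, $A\in\GL$, with that of $X$. Under this identification $V$, $P$ and $\pi$ do not depend on $A$.

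\subsubsection{Delaunay triangulations}

A \textit{triangulation} $\T$ is a combinatorial gluing of oriented triangles into a closed surface with vertex set $\Sigma$. For a given stratum there are finitely many, up to isomorphism. Let $H_\T$ be the space of real functions on oriented edges which are odd under reversal and sum to zero around each triangle. It is a copy of $H$.

Call $v\in(H_\T)_\C$ \textit{positive} if it makes every triangle non-degenerate and positively oriented. It then defines a translation surface $X_v$. Call $v$ \textit{Delaunay} if moreover the two angles opposite each edge sum to at most $\pi$. An edge for which equality holds is \textit{neutral}. The Delaunay vectors form a semialgebraic set $D_\T$ defined over $\Q$.

Dual to the Voronoi decomposition of $X$ is its decomposition into convex polygons inscribed in circles. The Delaunay triangulations of $X$ are exactly the triangulations refining it (\cite{MS}, \cite{BS}). We use three consequences.
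\begin{enumerate}
\item[(D1)] Any two Delaunay triangulations of $X$ are related by flips of neutral edges.
\item[(D2)] The open disk circumscribing a Delaunay triangle maps to $X\backslash\Sigma$ by a local translation extending the inclusion of the triangle.
\item[(D3)] Every Delaunay triangulation of a surface sufficiently near $X$ is a small deformation of a Delaunay triangulation of $X$.
\end{enumerate}
For (D3), note that the sides of the polygons satisfy the angle condition strictly, however the polygons are triangulated. After a small deformation one therefore obtains a Delaunay triangulation by triangulating each polygon separately. By (D1), all the others arise in the same way.

\subsection{Orbit closures}\label{closures}

Let $\M$ be the closure of $\GL\cdot X$. The results below are usually stated without marked points. They extend to marked points on passing to a regular cover branched over all of $\Sigma$.

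\subsubsection{Linear structure}

\begin{enumerate}
\item[(F1)] (\cite{EMM}, \cite{Fi2}) The set $\M$ is an algebraic subvariety of $\mathcal H$. Near each of its points it is a finite union of subspaces $U_\C$, where the $U\subset H$ are real subspaces of one fixed dimension, denoted $\dim\M$.
\end{enumerate}
We call these $U$ the \textit{tangent spaces} at the point. The points with more than one tangent space form a closed, invariant, nowhere dense subset of $\M$. Hence $X$ has only one, which we denote by $T$. We have $V\subset T$, and $T=V\oplus T_0$ with $T_0:=T\cap\ker\pi$.

\subsubsection{Galois conjugates and the Hodge star}

Throughout, $\sigma$ ranges over $\mathrm{Gal}(\overline\Q/\Q)$, which acts on the subspaces of $H_\C$ defined over $\overline\Q$.
\begin{enumerate}
\item[(F2)] (\cite{AEM}, \cite{Wr1}, \cite{Fi1}) The space $T$ is defined over a totally real number field, and $p(T)$ is symplectic. For each $\sigma$, either $T^\sigma=T$ or $p(T^\sigma)$ is orthogonal to $p(T)$.
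\end{enumerate}
In particular $T^\sigma=T$ as soon as $p(T^\sigma)$ and $p(T)$ meet non-trivially.

Define $J_X\in\End(H)$ as follows. If $\alpha$ is the harmonic form with absolute class $p(c)$, then $J_Xc$ is the relative class of $*\alpha$. This operator kills $\ker p$, preserves $V$ and $\ker\pi$, and depends continuously on $X$. Filip's theorems on real multiplication and twisted torsion say that each $T^\sigma$ is a mixed Hodge substructure of $H$ at every point of $\M$. We use them in the following form.
\begin{enumerate}
\item[(F3)] (\cite{Fi1}, \cite{Fi2}) For all $\sigma$ and all $A\in\GL$, the operator $J_{A\cdot X}$ preserves $T^\sigma$.
\end{enumerate}
The same holds at the other points of $\M$, for their own tangent spaces.

\subsubsection{The algebraic hull}

The spaces $T_0$ and $T^\sigma$ extend to $\SL$-equivariant bundles over the part of $\M$ with a single tangent space; we pass to a finite cover to avoid orbifold points. Almost everywhere refers to the affine measure on the unit-area locus.
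\begin{enumerate}
\item[(F4)] (Theorems 1.1 and 1.2 of \cite{EFW}) Let $E$ be $T_0$ or a conjugate $T^\sigma\ne T$, and let $R:=E\cap\ker p$. The algebraic hull of the $\SL$-cocycle on $E$ contains the group $\mathrm{Sp}(p(E))\ltimes\Hom(p(E),R)$ of automorphisms which fix $R$ pointwise and act symplectically on $p(E)$. Thus almost every fiber of a measurable equivariant subbundle of $\End(E)$ is normalized by this group.
\end{enumerate}

\section{A finite atlas for each orbit closure}\label{atlas}

\subsection{Pieces and atlases}\label{pieces}

\begin{defn}
A \textit{piece} is a triple $\pc=(\T,U,Z)$, where $\T$ is a triangulation, $U\subset H_\T$ is a subspace defined over $\overline\Q\cap\R$, and $Z$ is a connected component of $D_\T\cap U_\C$. Pieces which differ by an isomorphism of triangulations are identified.

Suppose that an edge is neutral for some $v\in Z$. Flipping it gives a triangulation $\T'$, an identification $H_\T=H_{\T'}$, and a unique piece $(\T',U,Z')$ with $v\in Z'$. We call this piece a \textit{neighbor} of $\pc$. The \textit{atlas} $\At(\pc)$ is the set of pieces reached from $\pc$ by repeatedly passing to neighbors. Its \textit{support} $|\At(\pc)|$ is the set of all surfaces $X_v$ with $v$ in one of its pieces.
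\end{defn}

Being a neighbor is a symmetric relation. A piece has at most one neighbor for each edge $e$ and each component of the subset of $Z$ on which $e$ is neutral. Components of semialgebraic sets over $\overline\Q\cap\R$ are finite in number, and they can be computed and compared (\cite{BPR}). So neighbors can be listed, and if $\At(\pc)$ is finite then a breadth-first search finds it and halts.

\begin{prop}\label{closed}
If $\At=\At(\pc)$ is finite, then $|\At|$ is closed in its stratum and $\GL$-invariant. Near $Y\in|\At|$ it lies in the union of finitely many subspaces $U_\C$, one for each way of writing $Y=X_v$ with $v\in Z$ and $(\T,U,Z)\in\At$.
\end{prop}
\begin{proof}
Suppose that $X_{v_n}\to Y$, with all $v_n$ in one piece $(\T,U,Z)$. By (D3), along a subsequence these triangulations are deformations of one Delaunay triangulation of $Y$, identified with $\T$ in one way. Then $v_n\to v\in D_\T$ with $Y=X_v$. Since $Z$ is closed in $D_\T$, we have $v\in Z$. This proves that $|\At|$ is closed, and also the last statement.

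Next let $v\in Z$, and let $v'\in U_\C$ be near $v$. By (D3), $X_{v'}$ has a Delaunay triangulation $\T'$ which is also Delaunay for $X_v$. By (D1), the piece $(\T',U,Z')$ containing $v$ belongs to $\At$. Semialgebraic sets are locally connected, so $v'\in Z'$ and $X_{v'}\in|\At|$. Since $U$ is real, this applies to $v'=A\cdot v$ for $A$ near the identity. Hence, for $Y\in|\At|$, the set of $A$ with $A\cdot Y\in|\At|$ is open and closed in the connected group $\GL$.
\end{proof}

Call a piece $(\T,U,Z)$ \textit{tangent to $\M$} if, for some $v\in Z$, the surface $X_v$ lies in $\M$ and has $U$ as a tangent space.

\begin{lem}\label{tangent}
If $\pc$ is tangent to $\M$, then so is every piece of $\At(\pc)$, and $|\At(\pc)|\subset\M$.
\end{lem}
\begin{proof}
The positive vectors form an open subset of $U_\C$. Let $\Omega$ be its component containing $Z$. The set of $v\in\Omega$ with $X_v\in\M$ is a closed analytic subset with non-empty interior, so it is all of $\Omega$. Hence $U$ is a tangent space at $X_v$ for every $v\in Z$. A neighbor shares such a $v$, and the same $U$.
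\end{proof}

\subsection{Empty disks}\label{disks}

Let $e$ be an edge of a Delaunay triangulation. By (D2) it is the image of a chord $[a,b]$ of an open disk $D$ under a local translation $\iota:D\to X\backslash\Sigma$. The map $\iota$ extends continuously to $\overline D$, and $\iota(a),\iota(b)\in\Sigma$.

At least one of the two open half-disks with diameter $[a,b]$ lies in $D$. We call its side of the chord the \textit{inner} side. If $z\in[a,b]$ is at distance at least $\rho$ from $a$ and $b$, then $D$ contains the open half-disk of radius $\rho$ about $z$ on the inner side.

\begin{lem}\label{return}
If $z,z+u\in D$ and $\iota(z)=\iota(z+u)$, then $|\langle u,b-a\rangle|\le|u|^2$.
\end{lem}
\begin{proof}
The local translations $\iota$ and $\iota(\cdot+u)$ agree at a point of the convex set $D\cap(D-u)$. They therefore agree on this set and on its closure. The same is true with $-u$ in place of $u$. So if the inequality fails, we may assume that $\langle u,b-a\rangle>|u|^2$. Placing the center of $D$ at the origin, we find
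\[\left(|a+u|^2-|a|^2\right)+\left(|b-u|^2-|b|^2\right)=2|u|^2-2\langle u,b-a\rangle<0.\]
Hence $a+u\in D$ or $b-u\in D$. In the first case $a$ lies in the closure of $D\cap(D-u)$, so $\iota(a+u)=\iota(a)\in\Sigma$. This is impossible, since $\iota(D)$ misses $\Sigma$. The second case is the same.
\end{proof}

\begin{cor}\label{once}
Let $e$ be a Delaunay edge.
\begin{enumerate}
\item[(a)] Suppose that a Euclidean disk of radius $4\rho$ is embedded in $X\backslash\Sigma$. Then $e$ meets the concentric disk of radius $\rho$ in at most one segment.
\item[(b)] Suppose that $e$ enters an open flat cylinder in $X\backslash\Sigma$, with core holonomy $u$, to distance at least $10|u|$ from its boundary. Then $|\mathrm{Re}(\hol(e)/u)|\le1$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Two such segments extend to disjoint parallel chords of the larger disk, each of length more than $6\rho$. Let $z_1,z_2\in[a,b]$ correspond to their midpoints, and set $\ell:=|z_2-z_1|$. Then $\ell>6\rho$ and $|b-a|>\ell+6\rho$. In the embedded disk, $\iota(z_2)$ differs from $\iota(z_1)$ by a vector $\delta$ perpendicular to $e$, with $|\delta|<2\rho$. After exchanging the indices if necessary, $\delta$ points to the inner side. Then $z_1+\delta\in D$ and $\iota(z_1+\delta)=\iota(z_2)$. For $u:=z_2-z_1-\delta$ we obtain
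\[|\langle u,b-a\rangle|=\ell\,|b-a|>\ell^2+36\rho^2>\ell^2+|\delta|^2=|u|^2,\]
contrary to Lemma \ref{return}.

(b) The disk $D$ contains a half-disk of radius $10|u|$ which maps into the cylinder. This half-disk contains two points differing by $u$, and they have the same image. Now apply Lemma \ref{return}.
\end{proof}

\subsection{Finiteness of pieces}\label{finiteness}

Let $(X_n,\omega_n)$ be a sequence in $\mathcal H$. After passing to a subsequence, the pointed curves $(X_n,\Sigma)$ converge to a stable curve $X_\infty$. Let $\mathcal C\to B$ be a Kuranishi family of $X_\infty$ over a polydisk (\cite{ACG}), so that $X_n=\mathcal C_{b_n}$ with $b_n\to0$. Near the $j^{\text{th}}$ node the family has the form
\[\zeta_j\zeta_j'=t_j,\qquad|\zeta_j|,|\zeta_j'|\le2,\]
where the $t_j$ are among the coordinates on $B$. These regions are disjoint from each other and from $\Sigma$. The \textit{neck} of size $r$ is $N_j(r):=\{|\zeta_j|,|\zeta_j'|<r\}$. Away from the nodes we use local coordinates on the fibers which depend holomorphically on the point of $B$. In this subsection $n$ is large, and all bounds are independent of $n$.

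The first lemma is a standard form of bounded distortion; compare the geometric compactification theorem of \cite{EKZ}.

\begin{lem}\label{distortion}
Let $\xi$ be a coordinate near a point of $X_\infty$ which is neither a node nor in $\Sigma$, and write $\omega_n=F_n(\xi)\,d\xi$. Then $F_n'/F_n$ is bounded near that point.
\end{lem}
\begin{proof}
Shrinking $B$, choose a meromorphic relative differential $\theta$ on $\mathcal C$ whose divisor contains no component of $X_\infty$. The functions $\omega_n/\theta$ have degree at most some fixed $d$. On a coordinate disk avoiding the nodes, $\Sigma$ and the divisor of $\theta$, they have holomorphic logarithms.

If the derivatives of these logarithms were unbounded on a smaller disk, then by Bloch's theorem their images would contain arbitrarily large disks. Then $\omega_n/\theta$ would take some value more than $d$ times, which is impossible. This proves the lemma away from the finitely many zeros and poles of $\theta$ on $X_\infty$. At those points, apply the maximum principle to the holomorphic function $F_n'/F_n$.
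\end{proof}

\begin{lem}\label{necks}
There is $r\in(0,1/4)$ such that, for every Delaunay edge $e$ of $X_n$ and every component $\gamma$ of $e\cap N_j(r)$,
\[\left|\int_\gamma d\arg\zeta_j\right|\le2\pi+1.\]
\end{lem}
\begin{proof}
Drop the index $j$, and write $\omega_n=f_n(\zeta)\,d\zeta/\zeta$, where $f_n$ has no zeros on the neck. By Lemma \ref{distortion}, $\zeta f_n'/f_n$ is bounded on the circles $|\zeta|=1$ and $|\zeta'|=1$. Hence
\[\zeta f_n'/f_n=k+\sum_{l\ge1}\left(a_l\zeta^l+a_l'\zeta'^{\,l}\right),\]
with $k=k_n\in\Z$ and with bounded coefficients. Set $w=x+iy:=\log\zeta$, a coordinate on the universal cover of the neck. Integrating, we find on $N(1/2)$ that
\[\omega_n=c_ne^{kw}e^{h_n}\,dw,\qquad h_n=O(|\zeta|+|\zeta'|),\]
for some $c_n\in\C^*$. We must bound the change of $y$ along $\gamma$. There are two cases.
\begin{enumerate}
\item[(i)] Suppose $k\ne0$. Take $r$ small enough that $|h_n|\le1/10$ on $N(r)$. Along $\gamma$ the argument of $\omega_n(\dot\gamma)$ is constant. So, modulo $2\pi$, the argument of $\dot w$ is within $1/10$ of $\vartheta-ky$ for some constant $\vartheta$. Thus $\gamma$ crosses the lines $\vartheta-ky\equiv\pi/2$ only upward, and the lines $\vartheta-ky\equiv-\pi/2$ only downward. Both families have spacing $2\pi/|k|$, so $y$ changes by at most $2\pi$.

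\item[(ii)] Suppose $k=0$. The constant Laurent coefficient of $e^{h_n}$ tends to $1$, as one sees on the circle $|\zeta|=|\zeta'|$. Let $u$ be the period of $\omega_n$ around the neck. Integrating the Laurent series term by term gives a primitive $z$ of $\omega_n$ with
\[\frac{2\pi i}{u}\,z=w+\phi_n(w),\]
where $\phi_n$ is $2\pi i$-periodic and $\phi_n,\phi_n'=O(|\zeta|+|\zeta'|)$ on $N(1/4)$. Choose $r_0$ so that $|\phi_n|,|\phi_n'|\le1/10$ on $N(r_0)$. Then $w+\phi_n$ is injective on the strip covering $N(r_0)$, and its image contains that strip shrunk by $1/10$ on each side.

Consequently, for $r\le e^{-100}r_0$, the neck $N(r)$ lies in a flat cylinder with core holonomy $u$, at distance more than $10|u|$ from its boundary. Now $\hol(\gamma)$ is a multiple of $\hol(e)$ by a number in $[0,1]$. By Corollary \ref{once}(b), the change in $y$ is at most
\[2\pi\,|\mathrm{Re}(\hol(\gamma)/u)|+1/5\le2\pi+1.\qedhere\]
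\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose on the contrary that there are $v_n\in D_\T$ with $X_n:=X_{v_n}\in\M$, and pairwise distinct tangent spaces $U_n\subset H_\T$ to $\M$ at $X_n$. Pass to a subsequence as above, along which also each $\arg t_j(b_n)$ converges. Let $B^*$ be the set of points of a small polydisk about $0$ at which each $t_j$ is non-zero, with argument at distance less than $1$ from that limit. Then $B^*$ is simply connected, and it contains $b_n$ for large $n$. Over $B^*$ the groups $H^1(\mathcal C_b,\Sigma;\R)$ are identified with one vector space $H_*$, together with its integer lattice.

We first claim that only finitely many subspaces of $H_*$ occur as tangent spaces to $\M$ over $B^*$. A surface of $\mathcal H$ is determined up to a scalar by its pointed curve. By (F1), the points of $B^*$ which underlie surfaces of $\M$ therefore form the intersection of $B^*$ with a closed analytic subset of $B$. The regular locus of this intersection is a relatively compact semianalytic set, so it has finitely many components (\cite{BM}). The tangent space is constant on each component, and every tangent space at a singular point also occurs at nearby regular points. This proves the claim.

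The two markings of $X_n$ differ by an integral isomorphism $\Phi_n:H_*\to H_\T$. By the claim, the spaces $\Phi_n^{-1}U_n$ range over a finite set. So we reach a contradiction if the $\Phi_n$ are bounded. That is, we must show that a fixed integral basis of $H_*$ takes bounded values on the Delaunay edges of $X_n$.

Take $r$ from Lemma \ref{necks}. Outside the necks $N_j(r/2)$ the family is smoothly trivial near $0\in B$. We choose a trivialization which preserves $\Sigma$, and which preserves $\zeta_j$ and $\zeta_j'$ where their respective moduli lie in $[r/2,1]$. Over $B^*$ the argument of $t_j$ varies by less than $2$. After a bounded twist in each annulus $r<|\zeta_j'|<1$, the trivialization thus extends over the necks so as to preserve $\arg\zeta_j$ on $N_j(r)$.

On one fiber, represent the basis by smooth closed forms which vanish near $\Sigma$ and are constant multiples of $d\arg\zeta_j$ on each $N_j(r)$. Let $\eta$ be the transport of one of these forms to $X_n$. Let $K\subset X_n$ be the complement of the necks $N_j(r/2)$ and of a fixed neighborhood of $\Sigma$ on which the forms vanish. On $K$, the form $\eta$ is bounded in a fixed finite set of coordinate charts.

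By Lemma \ref{distortion}, $F_n$ is nearly constant, up to scale, on coordinate disks of a fixed small size. Hence $K$ is covered by a bounded number of flat disks to which Corollary \ref{once}(a) applies, and in each of which $|\eta|$ has bounded integral along straight segments. We may assume that the disks meeting $\partial N_j(r/2)$ lie in $N_j(r)$.

Let $e$ be a Delaunay edge. It crosses each of these disks at most once, so $|\eta|$ has bounded integral over the part of $e$ outside the necks $N_j(r/2)$. A component of $e\cap N_j(r)$ which meets $N_j(r/2)$ passes through one of the disks meeting $\partial N_j(r/2)$. So there are boundedly many such components, and by Lemma \ref{necks} the integral of $\eta$ over each is bounded. The rest of $e$ lies outside the necks $N_j(r/2)$. Hence $\int_e\eta$ is bounded, as required.
\end{proof}

Fix a Delaunay triangulation $\T_0$ of $X$, with vector $v_0$. For a subspace $U\supset V$ defined over $\overline\Q\cap\R$, let $\pc_U$ be the piece $(\T_0,U,Z)$ with $v_0\in Z$.

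\begin{cor}\label{halts}
The atlas $\At(\pc_T)$ is finite, and its support is $\M$.
\end{cor}
\begin{proof}
By Lemma \ref{tangent} its pieces are tangent to $\M$. There are finitely many triangulations, finitely many tangent spaces for each by Theorem \ref{finite}, and finitely many components for each of those. The support lies in $\M$ and contains $X$. By Proposition \ref{closed} it is closed and invariant, so it equals $\M$.
\end{proof}

\section{Hodge spans and lower bounds}\label{lower}

Finiteness of $\At(\pc_U)$ shows only that $U$ is large enough; for instance, $\At(\pc_H)$ is always finite. We now construct a test showing that $U$ is not too large. From here on $X$ is algebraic. Then $V$ and $\pi$ are defined over $\overline\Q\cap\R$, and $V$ has finitely many conjugates $V^\sigma\subset H_\C$.

\subsection{Hodge spans}\label{spans}

\begin{defn}
The \textit{Hodge span} $L^\sigma$ is the smallest complex subspace of $H_\C$ which contains $V^\sigma$ and is invariant under $\pi$ and under $J_{A\cdot X}$ for all $A\in\SL$.
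\end{defn}

\begin{lem}\label{inside}
For every $\sigma$ we have $L^\sigma\subset T^\sigma_\C$. In particular $\dim L^\sigma\le\dim T$.
\end{lem}
\begin{proof}
The space $T^\sigma_\C$ contains $V^\sigma$, and by (F3) it is invariant under each $J_{A\cdot X}$. If $T^\sigma=T$ then it contains the image of $\pi$. Otherwise it is killed by $\pi$, by (F2).
\end{proof}

\begin{lem}\label{algebra}
Let $E$ be $T_0$ or a conjugate $T^\sigma\ne T$, and let $R:=E\cap\ker p$. The products of the operators $J_{A\cdot X}|_E$, $A\in\SL$, span the space of all endomorphisms of $E$ which kill $R$.
\end{lem}
\begin{proof}
We may assume $p(E)\ne0$. For $Y\in\M$ with a single tangent space, let $\mathcal A_Y\subset\End(E_Y)$ be the span of the non-empty products of the operators $J_{A\cdot Y}$. Its elements kill $R$. The family $\mathcal A_Y$ is equivariant and measurable, and its dimension is lower semicontinuous. So the set of $Y$ at which $\mathcal A_Y$ consists of all endomorphisms killing $R$ is open and invariant. Since $X$ has dense orbit, it suffices to show that this set is non-empty.

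By (F4) we may choose $Y$ so that $\mathcal A_Y$ is normalized by $\mathrm{Sp}(p(E))\ltimes\Hom(p(E),R)$. Write $J:=J_Y|_E$ and $Q:=J(E)$. Then $E=Q\oplus R$, and $J$ is a non-zero element of $\mathfrak{sp}(Q)$, extended by zero on $R$. Its conjugates under $\mathrm{Sp}(Q)$ span $\mathfrak{sp}(Q)$, which generates $\End(Q)$ as an algebra. For $u\in\Hom(Q,R)$ we have
\[(1+u)J(1-u)=J+uJ,\]
so $\mathcal A_Y$ also contains $\Hom(Q,R)$. Together, $\End(Q)$ and $\Hom(Q,R)$ span all endomorphisms killing $R$.
\end{proof}

\begin{cor}\label{values}
If $T^\sigma\ne T$, then $L^\sigma=T^\sigma_\C$. If $T^\sigma=T$ and $P^\sigma\ne P$, then $L^\sigma\supset(T_0)_\C$; if moreover $P^\sigma$ is not orthogonal to $P$, then $L^\sigma=T_\C$.
\end{cor}
\begin{proof}
By Lemma \ref{algebra}, $L^\sigma$ contains $E_\C$ as soon as it contains a vector of $E_\C$ outside $\ker p$. In the first case $V^\sigma$ contains such a vector for $E=T^\sigma$. In the second, $(1-\pi)V^\sigma$ contains one for $E=T_0$.

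If $P^\sigma$ is not orthogonal to $P$, then $L^\sigma$ contains a non-zero vector of $\pi V^\sigma\subset V_\C$. The operators $J_{A\cdot X}|_V$ form the $\SL$-conjugacy class of a complex structure, so they have no common eigenvector in $V_\C$. Hence $L^\sigma\supset V_\C$.
\end{proof}

\subsection{Certificates}\label{certificates}

We call a subspace \textit{rational} if it is defined over $\Q$.

\begin{defn}\label{certified}
A subspace $U\supset V$ defined over $\overline\Q\cap\R$ is \textit{certified} if at least one of the following holds:
\begin{enumerate}
\item[(a)] $P$ is rational, and $U$ is the smallest rational subspace containing $V$;
\item[(b)] $\dim L^\sigma\ge\dim U$ for some $\sigma$;
\item[(c)] $U$ is rational, $\dim p(U)\ge6$, and $\dim(V_\C+L^\sigma)\ge\dim U$ for some $\sigma$.
\end{enumerate}
\end{defn}

\begin{prop}\label{complete}
The tangent space $T$ is certified.
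\end{prop}
\begin{proof}
Suppose first that $P$ is rational, and let $W$ be the smallest rational subspace containing $V$. Every $p(T^\sigma)$ contains $P$, so $T$ is rational by (F2), and $T\supset W$.

For the reverse inclusion, note that the absolute periods of $X$ form a lattice $\Lambda$. Thus $X$ has a translation covering $f:X\to\C/\Lambda$, of degree $d$ say. Write $\Sigma=\{x_1,\dots,x_\kappa\}$, and let $\Delta$ be the group of integer vectors $(n_i)$ with $\sum n_i=0$ and $\sum n_if(x_i)=0$. Consider the surfaces in $\mathcal H$ which cover a torus with degree $d$ and satisfy the same relations. They form a closed invariant set, which is locally a finite union of linear subspaces of dimension $2+(\kappa-1)-\mathrm{rank}\,\Delta$. This number is the dimension of the $\Q$-span of the relative periods of $X$, which is $\dim W$. Hence $T=W$, and (a) holds.

Now suppose that $P$ is not rational. If $T$ is not rational, then (b) holds by Corollary \ref{values}. So let $T$ be rational. Then $p(T)$ contains a conjugate $P^\sigma\ne P$, and $\dim p(T)\ge4$. By Corollary \ref{values}, (c) holds if $\dim p(T)\ge6$, and (b) holds if some conjugate $P^\sigma\ne P$ is not orthogonal to $P$.

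It remains to exclude the case that $\dim p(T)=4$ and that the only other conjugate of $P$ is its orthogonal complement $P'$ in $p(T)$. We follow McMullen's argument for eigenforms (\cite{Mc}). In this case $P$ is defined over a real quadratic field $\Q(\sqrt D)$. For a suitable integer $m>0$, the endomorphism $\Psi$ of $H^1(X;\R)$ which is $m\sqrt D$ on $P$, $-m\sqrt D$ on $P'$ and zero on $p(T)^\perp$ is integral.

At each point of the orbit, these three subspaces are invariant under the Hodge star, and hence orthogonal for the Hodge inner product. So $\Psi$ has constant operator norm along the orbit. Near any point of $\M$ there are only finitely many integral endomorphisms of bounded norm. Locally, therefore, the absolute classes $p([\omega])$ along the orbit lie in finitely many two-dimensional eigenspaces. The same is then true on $\M$, so $\dim p(T)=2$. This is a contradiction.
\end{proof}

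\begin{prop}\label{sound}
If $U$ is certified and $\At(\pc_U)$ is finite, then $U=T$.
\end{prop}
\begin{proof}
By Proposition \ref{closed}, $\M\subset|\At(\pc_U)|$, and $T$ lies in the subspace $U'$ of a piece of this atlas containing $X$. The space $U'$ is obtained from $U$ by a change of marking. So $\dim U'=\dim U$ and $\dim p(U')=\dim p(U)$, and $U'$ is rational if $U$ is.

We claim that $\dim T\ge\dim U$. In case (a) we have $T\supset U$, as in the proof of Proposition \ref{complete}. In case (b) the claim is Lemma \ref{inside}. In case (c), $U'$ is rational and so contains $T^\sigma$. Hence $V_\C+L^\sigma\subset U'_\C$, and equality holds by dimension. Setting $m:=\dim p(U')\ge6$, we get
\[\dim p(T)=\dim p(T^\sigma)\ge\dim p(L^\sigma)\ge m-2>m/2.\]
So $p(T)$ and $p(T^\sigma)$ meet non-trivially inside $p(U')$. By (F2) we have $T^\sigma=T$, and hence $T_\C\supset V_\C+L^\sigma$. This proves the claim.

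It follows that $T=U'$, so one piece of the atlas is tangent to $\M$. By Lemma \ref{tangent} all of them are, and by its proof $U$ is a tangent space at $X$. As $X$ has only one tangent space, $U=T$.
\end{proof}

\begin{eg}
The space $U=V$ is always certified, by (b) with $\sigma$ the identity. For a lattice surface the search through $\At(\pc_V)$ is the familiar walk through the Delaunay regions of a Teichm\"uller disk (\cite{Bo}).

Condition (c) cannot be dropped. The orbit of the Arnoux--Yoccoz surface is dense in the hyperelliptic locus of $\mathcal H^{\mathrm{odd}}(2,2)$ (\cite{HLM}), where $T$ is rational and $\dim T=\dim p(T)=6$. The three conjugates of $P$ are the eigenspaces of $\varphi^*+(\varphi^*)^{-1}$, for a pseudo-Anosov map $\varphi$, and so they are pairwise orthogonal. Each Hodge span is therefore $V_\C$ or $(T_0)_\C$, and only (c) applies.
\end{eg}

\subsection{Computing the Hodge star}\label{star}

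The next proof uses the classical error identity of Prager and Synge (\cite{PS}).

\begin{lem}\label{numerics}
For an algebraic surface $Y$, the matrix of $J_Y$ can be computed to any prescribed precision.
\end{lem}
\begin{proof}
Fix a rational class $c$, and let $\alpha$ be the harmonic form representing $p(c)$. Let $\eta,\eta'$ be closed $L^2$ forms with harmonic parts $\alpha,\alpha'$. Harmonic, exact and coexact forms are mutually orthogonal in $L^2$, so
\[\|{*\eta}-\eta'\|^2=\|{*\alpha}-\alpha'\|^2+\|\eta-\alpha\|^2+\|\eta'-\alpha'\|^2\ge\|{*\alpha}-\eta'\|^2.\]
Enumerate the pairs $(\eta,\eta')$ of closed forms, with $\eta$ in the class $p(c)$, which are constant on the triangles of an iterated midpoint subdivision and have rational integrals along its edges. For these the left side is computable. By the density of piecewise linear functions in the Sobolev space $W^{1,2}$, it is arbitrarily small for suitable pairs. So we can approximate $*\alpha$ in $L^2$ with a guaranteed error.

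It remains to integrate $*\alpha$ along an edge $e$ of the given triangulation. Lift $e$ to the universal cover, and take small flat balls about its two endpoints. For a closed $L^2$ form $\beta$, let $I(\beta)$ be the difference between the means of a primitive of $\beta$ over these balls. If $\beta$ is harmonic, then $I(\beta)=\int_e\beta$ by the mean value property, which holds on cones as well. The Poincar\'e inequality on triangles, and on pairs of adjacent triangles, gives $|I(\beta)|\le C\|\beta\|$ with $C$ computable from the triangulation. Thus the computable number $I(\eta')$ approximates $\int_e{*\alpha}$ with a guaranteed error.
\end{proof}

\begin{cor}\label{search}
There is a procedure which, given $U$, halts if and only if $U$ is certified.
\end{cor}
\begin{proof}
Condition (a), the rationality of $U$ and the value of $\dim p(U)$ are decided by linear algebra over $\overline\Q$. By continuity, $L^\sigma$ is spanned by the images of a basis of $V^\sigma$ under the words in $\pi$ and the $J_{A\cdot X}$ with $A\in\mathrm{SL}_2\Q$. Each inequality in (b) or (c) therefore asserts that at least one of a countable list of minors is non-zero. These minors can be approximated arbitrarily well by Lemma \ref{numerics}, so a non-zero one is eventually detected.
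\end{proof}

\section{The algorithm}\label{algorithm}

We now state the steps of Algorithm \ref{main}, with comments in italics.

\begin{enumerate}
\item[(1)] Flip edges of the given triangulation until it is Delaunay, and call the result $\T_0$. Compute $V$, $P$, $\pi$ and the conjugates $V^\sigma$. Fix an enumeration $U_1,U_2,\dots$ of the subspaces of $H_{\T_0}$ which contain $V$ and are defined over $\overline\Q\cap\R$.\\
(\textit{The flips terminate; see \cite{BS}. By (F2), $T$ occurs in the enumeration.})

\item[(2)] For each $n\in\mathbb N$ and each $i\le n$:
\begin{enumerate}
\item[(a)] List the pieces reached from $\pc_{U_i}$ in at most $n$ steps, and test whether the list contains all neighbors of its members.\\
(\textit{See \S\ref{pieces}. This succeeds for all large $n$ exactly when $\At(\pc_{U_i})$ is finite.})

\item[(b)] Run $n$ steps of the procedure of Corollary \ref{search} on $U_i$.\\
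(\textit{This succeeds for all large $n$ exactly when $U_i$ is certified.})

\item[(c)] If both succeeded, return $U_i$ and the list of pieces, and halt.
\end{enumerate}
\end{enumerate}

By Corollary \ref{halts} and Proposition \ref{complete}, both tests eventually succeed for $U_i=T$, so the algorithm halts. By Proposition \ref{sound} the subspace returned is $T$, and by Corollary \ref{halts} the support of the list returned is $\M$.

\begin{remark}
We obtain no bound on the running time, because the proof of Theorem \ref{finite} is by compactness. The algorithm decides whether the Veech group is a lattice, but it does not determine that group when it is not one.
\end{remark}

\section{Lattice surfaces and illumination}\label{applications}

The atlas records every saddle connection, in the following sense.

\begin{lem}\label{saddle}
Two points of $\Sigma$ are joined by a saddle connection of $X$ if and only if the points with the same labels are joined by an edge of the triangulation of some piece of $\At(\pc_T)$.
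\end{lem}
\begin{proof}
An edge of a piece is a saddle connection on some surface of $\M$. It persists on nearby surfaces, and these include some $A\cdot X$.

Conversely, a saddle connection $s$ of $X$ is the major axis of a thin immersed ellipse whose closure meets $\Sigma$ only at the two ends of that axis. Choose $A\in\SL$ taking this ellipse to a disk. On $A\cdot X$ the center of the disk lies on a Voronoi 1-cell dual to $s$. So $s$ is an edge of every Delaunay triangulation of $A\cdot X$, and $A\cdot X$ lies in the support of the atlas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decide}]
(a) By Smillie's theorem (see \cite{SW}), $X$ is a lattice surface if and only if its orbit is closed, that is, if and only if $T=V$. The orbit is dense in its component of the stratum if and only if $T=H$. Algorithm \ref{main} returns $T$.

(b) Compute a Delaunay triangulation of $Y$. The atlas is closed under neighbors. So by (D1), $Y\in\M$ if and only if some isomorphism of triangulations carries the vector of $Y$ into one of the finitely many pieces. This is a finite number of semialgebraic conditions over $\overline\Q\cap\R$.

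(c) As usual, a trajectory ends when it meets a vertex. The polygon unfolds to an algebraic surface, on which we mark the set $\Sigma_0$ of preimages of the vertices. Let $x$ and $y$ be the given points. There is a trajectory from $x$ to $y$ if and only if some preimages $\tilde x$ and $\tilde y$ are joined by a straight segment whose interior misses $\Sigma_0$. Such a segment contains a saddle connection from $\tilde x$ to $\tilde y$ for the marking $\Sigma:=\Sigma_0\cup\{\tilde x,\tilde y\}$, and every such saddle connection is such a segment. For each of the finitely many pairs $(\tilde x,\tilde y)$, run Algorithm \ref{main} with this marking and apply Lemma \ref{saddle}.
\end{proof}

\end{document}
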